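# Gol'dberg's constant: a proof of the Bergweiler–Eremenko conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be holomorphic in the unit disk, and suppose that its numbers of zeros and of $1$-points are finite, positive and different. In 1973 Gol'dberg studied how small a concentric disk can contain all these points. We prove that the least radius is $\mu\approx0.0252896$, as Bergweiler and Eremenko conjectured, and we find all extremal functions. The main step is a reflection argument for a hyperbolic metric with a conical singularity.

## 1. Introduction

Call a holomorphic function $f$ in the unit disk $\mathbb D$ a *Gol'dberg function* if its number $N_0$ of zeros and its number $N_1$ of $1$-points, counted with multiplicity, are finite, positive and distinct. Put
$$N=N_0+N_1,\qquad E=E(f)=f^{-1}(\{0,1\}),\qquad \rho(f)=\max_{e\in E}|e|.$$
*Gol'dberg's constant* is $A_2=\inf\rho(f)$, taken over all Gol'dberg functions.

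**Previous results.** Gol'dberg [G], who credited the problem to E. A. Gorin, proved $0.0000038<A_2<0.0319$. He also showed that polynomials give the same infimum. Further lower bounds are due to Jenkins [J], to Blondel, Rupp and Shapiro [BRS], and to Batra [Ba]. The best bounds known to me are those of Bergweiler and Eremenko [BE]:
$$0.005874<A_2\le\mu\approx0.0252896 .$$
Their upper bound comes from the covering map
$$h:\mathbb D\setminus\{-\mu,\mu\}\to\mathbb C\setminus\{0,1\}$$
associated with the subgroup $\langle A^2,B\rangle$, where $A$ and $B$ are the standard loops around $0$ and $1$. This covering defines $\mu$. It extends to $\mathbb D$ with a double zero at $-\mu$ and a simple $1$-point at $\mu$.

Bergweiler and Eremenko conjectured that $A_2=\mu$. They proved $\rho(f)\ge\mu$ when $E$ has two points, and noted that even the case of three points was open.

A related question is Blondel's Belgian chocolate problem, which concerns real functions with a zero at $0$ and $1$-points at $\pm ia$. It was recently solved by Liu and by Ji, Wang and Yu; see [JWY]. That problem fixes the shape of $E$, whereas in Gol'dberg's problem both the number and the positions of the points are free.

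**Theorem.** *Every Gol'dberg function satisfies $\rho(f)\ge\mu$. Equality holds if and only if $f(z)=h(e^{i\theta}z)$ or $f(z)=1-h(e^{i\theta}z)$ for some real $\theta$. In particular, $A_2=\mu$.*

**Method.** Anderson, Sugawa, Vamanamurthy and Vuorinen [ASVV, §4] studied hyperbolic metrics with two cusps and a cone point through their developing maps. They showed that the reflection argument of Lehto, Virtanen and Väisälä [LVV] still works for such metrics, once the asymptotics at the singular points are taken into account. We use this idea as follows.

An area estimate reduces the problem to $N=3$ (§3). If an extremal function had three distinct points in $E$, we could arrange that it induces a complete hyperbolic metric with three cusps and one cone point of angle $4\pi$. The cone point would lie very near the orthocentre of the three cusps (§§4–5). We then reflect the metric in each circle through two cusps and the cone point. This shows that the developing map reverses the cyclic order of the cusps, which contradicts the known trace of its monodromy (§§6–7).

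**Quoted results.** Besides textbook facts and the Ahlfors–Bers theorem on dependence on parameters [AB], we use the following. Theorem numbers in [BE] refer to the arXiv version.

* **(A)** [BE, Theorems 1.4 and 1.5]. We have $\mu<0.027$. If $E(f)$ consists of one double zero and one simple $1$-point, then $\rho(f)\ge\mu$, with equality only for $f(z)=h(e^{i\theta}z)$.
* **(B)** [BE, Theorem 3.1]. If a loop in $\mathbb C\setminus\{0,1\}$ has winding numbers $N_0,N_1$ about $0,1$ and corresponds to a hyperbolic element $M\in\Gamma(2)$, then $|\operatorname{tr}M|\ge2(|N_0|+|N_1|)$.
* **(C)** Dubinin [D]. A union of at most $N$ segments $[0,e_j]$ with $|e_j|\le r$ has logarithmic capacity at most $4^{-1/N}r$.
* **(D)** Dedekind's functional equation [Ap, Theorem 3.4], in a case where the Dedekind sum vanishes. If $M=\begin{pmatrix}a&b\\2&1\end{pmatrix}\in SL_2(\mathbb Z)$, then
$$\log\eta(M\tau)-\log\eta(\tau)=\frac{\pi i(a+1)}{24}+\frac12\log\frac{2\tau+1}{i}.$$

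## 2. The metric and its monodromy

Let $\mathbb H$ be the upper half-plane and $\Lambda:\mathbb H\to\mathbb C\setminus\{0,1\}$ the modular covering, with group $\Gamma(2)$. For a Gol'dberg function $f$, let $\tau$ be the multivalued function on $\mathbb D\setminus E$ with $\Lambda\circ\tau=f$. The density
$$\sigma=\sigma_f=\frac{|\tau'|}{\operatorname{Im}\tau}$$
is single-valued. It satisfies $\Delta\log\sigma=\sigma^2$ away from $E$ and the critical points of $f$.

Near a point $e\in E$ of multiplicity $n$, each branch of $\tau$ has, up to the action of $SL_2(\mathbb Z)$, the form
$$\tau=\frac{n}{\pi i}\log(z-e)+\text{holomorphic}.\tag{1}$$
At $e\in E$, and at a simple critical point $c\notin E$, we have respectively
$$\sigma(z)\sim\frac1{|z-e|\log(1/|z-e|)},\qquad \sigma(z)\sim C|z-c|\quad(C>0).\tag{2}$$
Thus $e$ is a cusp and $c$ is a cone point of angle $4\pi$.

Let $M\in\Gamma(2)$ be the monodromy of $\tau$ along a positively oriented circle surrounding $E$, and put $t=t(f)=|\operatorname{tr}M|$. If $M$ were trivial or parabolic, we would have $N_0=0$, $N_1=0$ or $N_0=N_1$. So $M$ is hyperbolic. Traces in $\Gamma(2)$ are congruent to $2$ modulo $4$. Together with (B), this gives
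$$t\in\{6,10,14,\dots\},\qquad N\le t/2.\tag{3}$$
The translation length of $M$ is $2\pi\kappa$, where $\kappa=\pi^{-1}\operatorname{arccosh}(t/2)$.

**Lemma 1.** *If $t\in\{6,10\}$, then $M$ or $M^{-1}$ is conjugate in $PSL_2(\mathbb Z)$ to*
$$M_t=\begin{pmatrix}t-1&(t-2)/2\\2&1\end{pmatrix}.$$

*Proof.* Put $R=\begin{pmatrix}1&1\\0&1\end{pmatrix}$ and $L=\begin{pmatrix}1&0\\1&1\end{pmatrix}$. Every hyperbolic element of $PSL_2(\mathbb Z)$ is conjugate to a word $R^{a_1}L^{b_1}\cdots R^{a_k}L^{b_k}$ with positive exponents. Let $a=\sum a_i$ and $b=\sum b_i$. Expanding in $R-I$ and $L-I$ shows that the trace is at least $2+ab$, with equality only for $k=1$.

For an element of $\Gamma(2)$ the sum $a+b$ is even, because $R$ and $L$ reduce to transpositions in $SL_2(\mathbb F_2)\cong S_3$. If $k\ge2$, then either the word is $(RL)^2$, of trace $7$, or $ab\ge8$ and the trace exceeds $10$.

So $k=1$, both $a$ and $b$ are even, and $ab=t-2$. The word is $R^2L^2=M_6$, or $R^4L^2=M_{10}$, or $R^2L^4$. The last is conjugate to $M_{10}^{-1}$ by $\tau\mapsto-1/\tau$. ∎

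## 3. Reduction to trace 6

Choose a conformal map $w$ of $\mathbb H$ onto the strip $0<\operatorname{Im}w<\pi$ with $w\circ M=w-2\pi\kappa$. On a ring domain separating $E$ from $\partial\mathbb D$, take a branch of $\tau$ with monodromy $M$. The function
$$y=\operatorname{Im}w(\tau)\in(0,\pi)$$
is single-valued and harmonic there, and its outward flux is $2\pi\kappa$.

**Lemma 2.** *Let $t\in\{6,10\}$. Let $C$ be a smooth Jordan curve in $\mathbb D$ surrounding $E$, and let $\mathcal A$ be the $\sigma$-area inside $C$. Then*
$$\frac1{2\pi}\int_C\partial_n\log\sin y\,|dz|=\frac N3-\beta-\frac{\mathcal A}{2\pi},\qquad\text{where }|\beta|=\frac{t-6}{12}.\tag{4}$$

*Proof.* The expression $\psi=\log\operatorname{Im}\tau+4\log|\eta(\tau)|$ is invariant under $SL_2(\mathbb Z)$. It therefore defines a smooth function on $\mathbb D\setminus E$, and $\Delta\psi=-\sigma^2$.

In the normalization (1), $4\log|\eta(\tau)|$ equals $\frac n3\log|z-e|$ plus a harmonic function. The flux of $\log\operatorname{Im}\tau$ through small circles about $e$ tends to $0$. Green's formula gives
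$$\int_C\partial_n\psi\,|dz|=\frac{2\pi N}3-\mathcal A .$$

Since $\operatorname{Im}\tau=\sin y/|w'(\tau)|$, near $C$ we have
$$\psi=\log\sin y+\log|\eta^4(\tau)/w'(\tau)|.$$
So (4) holds with $2\pi\beta$ equal to the change of $\arg(\eta^4/w')$ along a path in $\mathbb H$ from $\tau$ to $M\tau$.

The form $\eta^4d\tau$ is invariant under $SL_2(\mathbb Z)$ up to constant factors. Hence $|\beta|$ does not change when $M$ is conjugated or inverted, and we may take $M=M_t$. Let $\xi_\pm$ be its fixed points. Then
$$w'(\tau)=\frac{\text{const}}{(\tau-\xi_+)(\tau-\xi_-)},\qquad M\tau-\xi_\pm=\frac{\tau-\xi_\pm}{(2\tau+1)(2\xi_\pm+1)} .$$
The numbers $2\xi_\pm+1$ are the eigenvalues of $M_t$, so they are positive. Thus $\arg w'$ changes by $2\arg(2\tau+1)$, where the argument is taken in $(0,\pi)$. By (D), $\arg\eta^4$ changes by $\pi t/6-\pi+2\arg(2\tau+1)$. The difference is $\pi(t-6)/6$. ∎

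**Proposition 3.** *If $\rho(f)\le0.027$, then $t(f)=6$ and $\{N_0,N_1\}=\{1,2\}$.*

*Proof.* As in [BE], we begin with Dubinin's theorem. Put $r=0.027$ and $K=\bigcup_{e\in E}[0,e]$. The ring $\mathbb D\setminus K$ is conformally a cylinder
$$\{(s,\theta):0<s<m_0,\ \theta\in\mathbb R/2\pi\mathbb Z\},$$
with $s$ increasing outward. Its length $m_0$ is the least energy of a probability measure on $K$ for the Green kernel $\log|(1-\bar\zeta z)/(z-\zeta)|$. By (C),
$$m_0\ge\log\frac1r+\log(1-r^2)+\frac{\log4}N>3.611+\frac{\log4}N.\tag{5}$$
The mean of $y(s,\cdot)$ is linear in $s$, with slope $\kappa$, and lies in $(0,\pi)$. Hence $m_0\le\pi/\kappa$.

If $t\ge18$, then $\pi/\kappa<3.42$, contrary to (5). If $t=14$, then $\pi/\kappa<3.75$, whereas $N\le7$ and (5) give $m_0>3.80$.

Suppose that $t=10$. Then $N\le5$, $m_0>3.888$ and $\kappa=0.7297\ldots$. Take a closed subcylinder of length $m=3.88$, and translate $s$ so that it is $0\le s\le m$. Let $P(s)$ be the mean of $\log\sin y(s,\cdot)$. By (4),
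$$P'(0)\le\tfrac53+\tfrac13=2.\tag{6}$$

We now bound $P'(0)$ from below. Put $\delta=\pi-\kappa m$, so that $0.31<\delta<0.32$. The function $(\pi-d)\cot d$ is convex for $0<d\le\pi/2$. Let $\ell(d)$ be its tangent line at $d=\delta$. Since $\ell(\delta)<11$ and $\ell'<-27$, we have $\ell(d)<-1$ for $d\ge\pi/2$. We claim that
$$(v-u)\cot u\ge\ell(u+\pi-v)\qquad(0<u,v<\pi).\tag{7}$$
Let $d=u+\pi-v$, so $d>u$. If $d\le\pi/2$, the left side is $(\pi-d)\cot u\ge(\pi-d)\cot d\ge\ell(d)$. If $d>\pi/2$, it suffices to note that the left side is always at least $-1$. Indeed, it is at least $-u\cot u$ when $u\le\pi/2$, and at least $(\pi-u)\cot u$ when $u\ge\pi/2$.

Seen from $(s,\theta)$, the end $s=m$ has harmonic measure $s/m$. By rotation invariance there are probability measures $p_s,q_s$ on the circle such that
$$y(s,\theta)=\iint\Big(u+\frac sm(v-u)\Big)\,dp_s(a)\,dq_s(b),$$
where $u=y(0,\theta+a)$ and $v=y(m,\theta+b)$. On the closed cylinder, $y$ stays in a compact subinterval of $(0,\pi)$. Concavity of $\log\sin$, Taylor's formula and (7) therefore give, uniformly in $\theta$,
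$$\log\sin y(s,\theta)\ge\iint\Big(\log\sin u+\frac sm\,\ell(u+\pi-v)\Big)\,dp_s\,dq_s-O(s^2).$$
Now average over $\theta$. The mean of $u+\pi-v$ is $\pi-\kappa m=\delta$, so
$$P'(0)\ge\frac{\ell(\delta)}m=\kappa\cot\delta>0.72\cdot3>2.$$
This contradicts (6). Hence $t=6$, and (3) gives $N=3$. ∎

## 4. Passing to a complete metric

Let $\mathcal F$ be the class of Gol'dberg functions with $t(f)=6$. By (3), they all have $\{N_0,N_1\}=\{1,2\}$. By (A) and Proposition 3, $h\in\mathcal F$.

Call $f\in\mathcal F$ *complete* if it has finitely many critical points and $\sigma_f(z)\to\infty$ as $|z|\to1$. Critical points are always counted with multiplicity.

For a complete $f$, let $\mathcal B$ be the finite Blaschke product whose zeros are the critical points outside $E$. Ahlfors' method gives
$$\sigma_f(z)\ge\frac{2|\mathcal B(z)|}{1-|z|^2}.\tag{8}$$
To see this, let $s<1$ and $\lambda_s=2s/(1-s^2|z|^2)$. The function $\log(|\mathcal B|\lambda_s/\sigma_f)$ is smooth on $\mathbb D\setminus E$ and tends to $-\infty$ at $E\cup\partial\mathbb D$. At a positive maximum its Laplacian $\lambda_s^2-\sigma_f^2$ would be positive, which is impossible. Letting $s\to1$ proves (8).

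By (2) and (8), the metric of a complete function is complete on $\mathbb D\setminus E$ in the usual sense.

**Lemma 4.** *Let $f_n\in\mathcal F$ and $\rho(f_n)\le r_0<1$. A subsequence converges locally uniformly to some $f\in\mathcal F$, and its zeros and $1$-points converge to those of $f$. If all the $f_n$ are complete with at most $k$ critical points, then so is $f$.*

*Proof.* Let $C$ be a concentric circle in the annulus $r_0<|z|<1$. The loops $f_n(C)$ have hyperbolic monodromy, so none lies in a small neighbourhood of $0$, $1$ or $\infty$. They therefore all meet a fixed compact subset of $\mathbb C\setminus\{0,1\}$.

By the Schwarz–Pick lemma, a subsequence converges on the annulus to a map into $\mathbb C\setminus\{0,1\}$. By the maximum principle it converges in $\mathbb D$. The loop $f(C)$ is homotopic to $f_n(C)$ for large $n$, so $f\in\mathcal F$. Hurwitz's theorem gives the assertions about zeros, $1$-points and the number of critical points.

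Finally, along a further subsequence the Blaschke products in (8) converge to a finite Blaschke product, possibly a unimodular constant. Passing to the limit in (8) shows that $\sigma_f\to\infty$ at $\partial\mathbb D$. ∎

It follows that
$$r:=\min_{f\in\mathcal F}\rho(f)$$
is attained, and $0<r\le\mu$. We call the minimizers *extremal*.

**Lemma 5.** *Let $f\in\mathcal F$ and $\rho(f)<s<1$. There are a complete $F\in\mathcal F$ and a conformal injection $\varphi:\{|z|<s\}\to\mathbb D$ such that $\varphi(0)=0$, $F\circ\varphi=f$ and $E(F)=\varphi(E(f))$.*

*Proof.* Take a circle $|z|=s'\in(s,1)$ containing no critical point. Inscribe in it a polygon with $\sigma$-geodesic sides. If the sides are short enough, this is a Jordan curve that surrounds $\{|z|\le s\}$ and contains no critical point. Discard its exterior.

To each side attach a hyperbolic half-strip, bounded by that side and the two perpendicular outward rays. At a vertex with interior angle $\alpha$, fill the gap between the two rays with an infinite hyperbolic sector of angle $3\pi-\alpha$. This angle is allowed to exceed $2\pi$. The total angle at the vertex becomes $4\pi$.

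On the resulting Riemann surface $X$, the map $\tau$ continues isometrically across the seams and has a simple critical point at each vertex. Thus $\Lambda\circ\tau$ extends $f$ from the inside of the polygon to $X$. The extension omits $0$ and $1$ on the added pieces, and it has finitely many critical points.

Add the ideal boundary arcs of the pieces. This gives a compact bordered Riemann surface homeomorphic to a closed disk, with branches of $\tau$ as boundary charts. Map it conformally onto $\overline{\mathbb D}$, sending $0$ to $0$. This defines $\varphi$ and $F$.

By Schwarz reflection, the branches of $\tau$ now extend locally conformally across $\partial\mathbb D$, and they map it into $\partial\mathbb H$. Hence $\sigma_F\to\infty$ at $\partial\mathbb D$. The monodromy around $E$ is unchanged, so $F\in\mathcal F$. ∎

Next we move the critical values, by a variation of Schiffer's type. Let $F\in\mathcal F$ be complete with $k$ critical points. Suppose that $E(F)=\{e_1,e_2,e_3\}$ has three distinct points, so that none of them is critical.

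Let $\mathcal V$ be the space of rational vector fields $V(z)\partial_z$ that are regular on the unit circle, are tangent to it, and have $VF'$ holomorphic in $\mathbb D$. It is a finite-dimensional real vector space.

**Lemma 6.** *For small $V\in\mathcal V$ there is a complete $F_V\in\mathcal F$ with $k$ critical points such that $E(F_V)$ consists of points $e_j(V)$ that are $C^1$ in $V$ and satisfy*
$$e_j(V)=e_j-V(e_j)+o(\|V\|).$$
*If $k\ge2$, the triples $(e_1(V),e_2(V),e_3(V))$ fill a neighbourhood of $(e_1,e_2,e_3)$.*

*Proof.* Take a smooth cutoff $\chi$ that equals $1$ near the critical points and is supported in small disks around them, compactly contained in $\mathbb D\setminus E$. Put $G=F+\chi VF'$.

For small $V$, the map $G$ has the same zeros and $1$-points as $F$. It is holomorphic off $\operatorname{supp}\nabla\chi$. On that set it is an orientation-preserving local diffeomorphism, with Beltrami coefficient
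$$G_{\bar z}/G_z=\chi_{\bar z}V+O(\|V\|^2),$$
which depends real-analytically on $V$. By Rouché's theorem, $G$ has $k$ critical points.

By [AB] there are quasiconformal self-maps $\Phi_V$ of $\mathbb D$ with the same Beltrami coefficient as $G$, depending smoothly on $V$, with $\Phi_0=\mathrm{id}$. Their derivative at $0$ in the direction $V$ is a vector field tangent to $\partial\mathbb D$, with $\bar\partial$-derivative $\chi_{\bar z}V$. The smooth field $(\chi-1)V$ has the same two properties. So the two fields differ by an infinitesimal automorphism of $\mathbb D$, depending linearly on $V$. After composing $\Phi_V$ with suitable automorphisms, we may assume that they agree.

Put $F_V=G\circ\Phi_V^{-1}$ and $e_j(V)=\Phi_V(e_j)$. Then $F_V$ is holomorphic and belongs to $\mathcal F$. It is complete because $\Phi_V$ extends conformally across $\partial\mathbb D$.

Now let $k\ge2$. Consider the rational vector fields whose poles are bounded by the critical divisor of $F$ plus its mirror image in $\partial\mathbb D$. They are the sections of a line bundle of degree $2k+2\ge6$ on the sphere. Hence their values at the six points $e_j,1/\bar e_j$ can be prescribed arbitrarily.

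Prescribe mirror-symmetric values, and average the resulting field with its mirror image. This shows that $V\mapsto(V(e_j))_j$ maps $\mathcal V$ onto $\mathbb C^3$. The last assertion follows from the implicit function theorem. ∎

**Proposition 7.** *If some extremal $f$ has three distinct points in $E(f)$, then there is a complete extremal $g$ with three distinct points in $E(g)$ and at most one critical point.*

*Proof.* For $r<s<1$, take $F_s$ and $\varphi_s$ from Lemma 5. Let $k_s$ be the number of critical points of $F_s$.

Consider the numbers $\lambda\in(0,1]$ for which $\lambda E(F_s)=E(F)$ for some complete $F\in\mathcal F$ with at most $k_s$ critical points. This set contains $1$. It is compact, by Lemma 4 and the bound $\rho\ge r$ on $\mathcal F$. Let $\lambda_s$ be its least element and $g_s$ a corresponding function. By Lemma 6, $g_s$ has at most one critical point.

The Schwarz lemma gives
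$$r\le\rho(g_s)=\lambda_s\max_{e\in E(f)}|\varphi_s(e)|\le\lambda_s r/s .$$
Hence $\lambda_s\to1$ as $s\to1$. By the equality case of the Schwarz lemma, every limit of the maps $\varphi_s$ is a rotation. Lemma 4 now gives a complete limit $g$ of the $g_s$, with at most one critical point, for which $E(g)$ is a rotation of $E(f)$. ∎

## 5. The position of the cone point

In §§5–6, let $g$ be as in Proposition 7, with $E=\{e_1,e_2,e_3\}$ and $\sigma=\sigma_g$.

**Proposition 8.** *The function $g$ has exactly one critical point $c$. The points $e_j$ form an acute triangle with $c$ in its interior. For $\{i,j,k\}=\{1,2,3\}$, the closed disk bounded by the circle through $e_i,e_j,c$ lies in $\mathbb D$ and does not contain $e_k$.*

*Proof.* **Existence of $c$.** Suppose that $g$ has no critical point. Then $\sigma$ is the complete hyperbolic metric of $\mathbb D\setminus E$. By Gauss–Bonnet, the simple closed geodesic $C$ surrounding the three cusps encloses area $4\pi$.

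On the other hand, $\tau$ maps $C$ to the axis of $M$, where $y=\pi/2$. So the left side of (4) vanishes. Since $N=3$ and $\beta=0$, formula (4) gives area $2\pi$, a contradiction.

**The extremal equations.** By Lemma 6 and extremality, no $V\in\mathcal V$ has $\operatorname{Re}(V(e_j)/e_j)>0$ for all $j$ with $|e_j|=r$. By separation of convex sets, there are weights $p_j\ge0$ on these indices such that $\sum p_j=1$ and
$$\sum p_j\operatorname{Re}\frac{V(e_j)}{e_j}=0\qquad(V\in\mathcal V).$$
Apply this to the fields
$$V(z)=z\Big(aQ(z)-\overline{aQ(1/\bar z)}\Big),\qquad a\in\mathbb C,\qquad Q(z)=\frac1z\ \text{ or }\ \frac1{z(z-c)},$$
which belong to $\mathcal V$. Put $q=r^2$. For $|e_j|=r$ we have $1/\bar e_j=e_j/q$, so we obtain
$$\sum p_j\big(Q(e_j)-Q(e_j/q)\big)=0.$$
Write $e_j=ru_j$ and $c=rb$. The two choices of $Q$ give
$$\sum p_ju_j=0,\qquad S(b)=q^2S(qb),\qquad\text{where }S(z)=\sum\frac{p_j}{u_j(u_j-z)}.\tag{9}$$

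The first equation forces at least two weights to be positive. If exactly two are, the corresponding points are $\pm u$ and $S(z)=1/(u^2-z^2)$. The second equation then gives $q^2=1$, which is false. So all three weights are positive. Thus all $|u_j|=1$, and the triangle is acute because it contains its circumcentre in its interior.

Its orthocentre is $o=u_1+u_2+u_3$, and $|o|<1$. Since $S(z)=-z^{-2}+O(z^{-4})$ at infinity,
$$S(z)=-\frac{z-o}{\prod_j(z-u_j)}.$$
Also $\prod_j(z-u_j)=z^2(z-o)-u_1u_2u_3(1-\bar oz)$. Therefore
$$\frac1{S(z)}=-z^2+\frac{u_1u_2u_3}{H(z)},\qquad H(z)=\frac{z-o}{1-\bar oz}.$$
The second equation in (9) becomes
$$H(b)=q^2H(qb).$$
This also holds if $S(b)=S(qb)=0$, since then both sides vanish.

As $|qb|=r|c|<1$, we get $|H(b)|<q^2=r^4$. So $b\in\mathbb D$, and its hyperbolic distance from $o$, in curvature $-1$, is less than $\log(4/3)$.

**The three disks.** Let $\alpha<\pi/2$ be the angle of the triangle at $u_k$. For $z\in\mathbb D$, let $\vartheta(z)\in(0,\pi)$ be the angle at $u_i$ between two arcs from $u_i$ to $u_j$: the minor arc of the unit circle, and the circular arc through $z$.

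On the chord $u_iu_j$ we have $\vartheta=\alpha$. The orthocentre lies on the mirror image of the minor arc in this chord, so $\vartheta(o)=2\alpha$. Moreover, $\log\tan(\vartheta/2)$ is the signed hyperbolic distance to the geodesic with endpoints $u_i,u_j$. Hence
$$\tan\frac{\vartheta(b)}2=x\tan\alpha\qquad\text{for some }x>\tfrac34 .$$
Since $\tan(\alpha/2)<\frac12\tan\alpha$, it follows that $\vartheta(b)>\alpha$. So $b$ lies strictly on the same side of the chord as $u_k$. This holds for all three chords, so $b$ is inside the triangle.

The disk whose boundary passes through $u_i,u_j,b$ contains the open chord. It therefore meets $\mathbb D$ in the region $\vartheta<\vartheta(b)$, and its closure does not contain $u_k$. Its radius is
$$\frac{\sin\alpha}{\sin(\vartheta(b)-\alpha)}=\frac{1+x^2\tan^2\alpha}{2x-1+x^2\tan^2\alpha}\le2 .$$
After scaling by $r$, this disk lies in $\{|z|\le5r\}\subset\mathbb D$. ∎

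## 6. Reflection through two cusps and the cone point

Let $U$ be the interior of one of the three disks in Proposition 8. Take a branch of $\tau$ on $\overline U\setminus E$. Compose it with a Möbius map $\mathbb H\to\mathbb D$ to obtain a map $T$ with $T(c)=0$. By (1), $T$ extends continuously to $\overline U$, with unimodular values at the two cusps.

**Lemma 9.** *The map $T$ has no zero in $\overline U\setminus\{c\}$. As $z$ runs counterclockwise over $\partial U\setminus\{c\}$, the argument of $T(z)$ increases strictly, by $2\pi$ in total.*

*Proof.* We first show that $\partial U$ is strictly convex for $\sigma$ away from the three singular points. For metrics without cone points, convexity of disks goes back to Jørgensen [Jø]. We follow the comparison argument of [LVV] and [ASVV].

Let $z^*$ denote reflection in $\partial U$. Put
$$U'=\{z\in U:z^*\in\mathbb D\setminus E\},\qquad\sigma^*(z)=\sigma(z^*)\Big|\frac{\partial z^*}{\partial\bar z}\Big|,\qquad v=\log\frac{\sigma}{\sigma^*}.$$
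The domain $U'$ is $U$ with a closed disk and one point removed. The only zero of $\sigma$ lies on $\partial U$. So both densities are smooth and positive in $U'$, and
$$\Delta v=\sigma^2-(\sigma^*)^2.\tag{10}$$

By completeness and (2), $v\to-\infty$ at the boundary points of $U'$ inside $U$. At every point of $\partial U$ we have $v\to0$. At the three singular points this follows from (2), because $|z^*-p|/|z-p|\to1$ as $z\to p\in\partial U$.

By (10), $v$ has no positive maximum, so $v\le0$. Equation (10) has the form $\Delta v=av$ with $a>0$, and $a$ is bounded near each regular point of $\partial U$. The strong maximum principle and Hopf's lemma give $\partial_nv>0$ on $\partial U\setminus(E\cup\{c\})$, where $n$ is the outward normal.

If $R_U$ is the radius of $U$ and $k_\sigma$ is the geodesic curvature of its boundary, then
$$\partial_nv=2\big(\partial_n\log\sigma+1/R_U\big)=2\sigma k_\sigma .$$
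Thus $k_\sigma>0$, as claimed.

The space $\overline U\setminus E$, with its intrinsic $\sigma$-distance, is locally compact. It is complete because the cusps are at infinite distance. So $c$ is joined to any other point $p$ of this space by a shortest path.

By strict convexity, the short geodesic between two points of $\overline U$ near a regular boundary point lies in $U$, except possibly for its endpoints. Hence the shortest path is a smooth geodesic whose interior lies in $U$. If $p\in\partial U$, the path meets $\partial U$ transversally at $p$, since a tangent geodesic would lie locally outside $U$.

The image of the path under $T$ is a hyperbolic geodesic starting at $0$, that is, a radial segment. So $T(p)\ne0$, and the derivative of $\log T$ along the path at $p$ is positive.

If $p\in\partial U$, the counterclockwise tangent to $\partial U$ is obtained from the direction of the path by a rotation through an angle in $(0,\pi)$. Since $\log T$ is holomorphic near $p$, the derivative of $\arg T$ along $\partial U$ is positive at $p$. By continuity at the two cusps, $\arg T$ is strictly increasing on $\partial U\setminus\{c\}$.

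Finally, $T(z)/(z-c)^2$ is continuous and zero-free on $\overline U$, so it has a continuous logarithm. Along $\partial U\setminus\{c\}$, the argument of $z-c$ increases by $\pi$. Hence $\arg T$ increases by $2\pi$. ∎

## 7. Proof of the Theorem

Suppose that some extremal function has three distinct points in $E$. Take $g$ from Proposition 7, and label the vertices $e_1,e_2,e_3$ counterclockwise, with indices modulo $3$.

Fix a branch of $\tau$ on the closed triangle minus its vertices. Define $T$ from this branch as in §6. It extends continuously to the vertices.

The subtriangle $c\,e_i\,e_{i+1}$ is positively oriented and is inscribed in one of the disks $U$. By Lemma 9, the change $\theta_i$ of $\arg T$ along the side $[e_i,e_{i+1}]$ equals its change along the arc of $\partial U$ from $e_i$ to $e_{i+1}$ that avoids $c$. This arc runs counterclockwise, so
$$0<\theta_i<2\pi .$$

The three subtriangles cover the triangle. Hence the only zero of $T$ in the triangle is the double zero at $c$, and
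$$\theta_1+\theta_2+\theta_3=4\pi .$$
The numbers $2\pi-\theta_i$ are therefore positive and have sum $2\pi$. This means that $T(e_1),T(e_2),T(e_3)$ are distinct and lie in *clockwise* order on the unit circle.

Equivalently, the cusps $\xi_i=\tau(e_i)\in\mathbb Q\cup\{\infty\}$ are distinct and in decreasing cyclic order. After changing the branch of $\tau$ by an element of $\Gamma(2)$, we may assume that they are finite.

Write $\xi_i=a_i/b_i$ in lowest terms, with $b_i>0$, and let $\mathbf v_i=(a_i,b_i)^{\mathsf T}$. The integers
$$d_i=\det(\mathbf v_i,\mathbf v_{i+1})=b_ib_{i+1}(\xi_i-\xi_{i+1})$$
are nonzero, and $d_1d_2d_3<0$.

Let $\gamma_i$ be the loop that goes straight from $c$ towards $e_i$, circles $e_i$ once counterclockwise, and returns. By (1) with $n=1$, its monodromy is
$$P_i=I+2J_i,\qquad J_i\mathbf x=\det(\mathbf v_i,\mathbf x)\,\mathbf v_i .$$
The loop $\gamma_1\gamma_2\gamma_3$ is freely homotopic to a circle surrounding $E$, and its monodromy is $P_1P_2P_3$. Direct computation gives
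$$\operatorname{tr}J_i=0,\qquad\operatorname{tr}(J_iJ_{i+1})=-d_i^2,\qquad\operatorname{tr}(J_1J_2J_3)=d_1d_2d_3 .$$
Consequently
$$\operatorname{tr}(P_1P_2P_3)=2-4(d_1^2+d_2^2+d_3^2)+8d_1d_2d_3\le2-12-8=-18 .$$
This contradicts $t(g)=6$.

So every extremal $f\in\mathcal F$ has exactly two points in $E(f)$. Then $f$ or $1-f$ has one double zero and one simple $1$-point. By (A) and the bound $r\le\mu$, we conclude that $r=\mu$, and that the extremal functions are exactly $h(e^{i\theta}z)$ and $1-h(e^{i\theta}z)$.

Finally, let $f$ be any Gol'dberg function with $\rho(f)\le\mu$. By Proposition 3, $f\in\mathcal F$. Hence $\rho(f)=\mu$, and $f$ is one of these extremal functions. ∎
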